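\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\LD}{{\rm LOGDCFL}}

\title{The exact complexity of the word problem\\ of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the word problem of Richard Thompson's group $V$ is complete for
\LD, the class of problems that reduce in logarithmic space to deterministic
context-free languages. The best previous lower bound was NC$^1$-hardness.
We solve this word problem in space $O(\log^2 n/\log\log n)$, a bound that
holds for all of \LD, and also in time $O(n\log^3 n)$. For the groups $F$ and
$T$ we prove that the word problem is hard for tree evaluation.

We also show that $n\log n$, and $n^{\alpha}$ for every rational $\alpha>1$,
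are distortion functions of $V$. Hence the distortions of $V$ and the Dehn
functions of finitely presented groups differ up to linear equivalence. This
answers a question of Birget.
\end{abstract}

\section{Introduction}

Thompson's group $V$ is infinite, simple and finitely presented (see
\cite{CFP}). Its elements replace prefixes of words, so they can be viewed as
invertible operations on a stack. Birget \cite{Bi04} proved that the word
problem of $V$ is in AC$^1$, in DSpace$(\log^2 n)$, and in DTime$(n^3)$.
Lehnert and Schweitzer \cite{LS} showed that its complement is context-free.
Refining their argument, Birget \cite{Bi26} placed it in \LD\ and in
DTime$(n^2)$. In the other direction, Bartholdi, Figelius, Lohrey and Wei\ss\
\cite{BFLW} proved that the word problems of $F$, $T$ and $V$ are NC$^1$-hard.
So the complexity of these problems was only located between the first and the
third of the classes
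\[
{\rm NC}^1\ \subseteq\ {\rm L}\ \subseteq\ \LD\ \subseteq\ {\rm AC}^1 ,
\]
where L is deterministic logarithmic space.

Our main result, Theorem \ref{main}, closes this gap for $V$: {\em the word
problem of $V$ is \LD-complete}. In Section 3 we also lower the space and time
bounds. For $F$ and $T$ we do not obtain the exact complexity, but we show in
Section 4 that a logarithmic-space algorithm for either group would put tree
evaluation in L.

Birget \cite{Bi04} also proved that the distortions of $V$ and the Dehn
functions of finitely presented groups coincide up to polynomial equivalence.
He asked whether they coincide up to linear equivalence. In Section 5 we show
that they do not.

\medskip

We need the following notions from complexity theory. The class \LD\ consists
of the languages that have a logarithmic-space many-one reduction to a
deterministic context-free language. By Sudborough's theorem \cite{Su}, these
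are the languages accepted in polynomial time by deterministic Turing machines
with a logarithmic work tape and one unbounded stack.

A {\em uniform projection} is a many-one reduction $u\mapsto R(u)$ with two
properties. First, $|R(u)|$ is polynomially bounded and is computable from
$n=|u|$ in time $O(\log n)$. Second, given $n$ and $i$ in binary, the $i$th
letter of $R(u)$ is computable in time $O(\log n)$, with random access to at
most one letter of $u$. Such a reduction is in particular a uniform AC$^0$
reduction and a logarithmic-space reduction.

An instance of {\em tree evaluation} \cite{CMWBS} is a complete binary tree in
which each leaf carries a value in $\{0,\dots,K-1\}$, and each inner vertex
carries the table of a binary operation on this set. The values are propagated
to the root, and the question is whether the root receives $0$. Cook and Mertz
\cite{CM} solved this problem in space $O(\log n\,\log\log n)$. It is not known
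to be in L.

\section{The Thompson groups}

We use the alphabet $\{0,1\}$, and groups act on the left. The {\em cone} $w$
is the set $w\{0,1\}^{\omega}$. A {\em table} is a bijection
$x_i\mapsto y_i$ between two finite maximal prefix codes, called its
{\em domain code} and its {\em image code}. It defines the permutation
$x_iz\mapsto y_iz$ of $\{0,1\}^{\omega}$. These permutations form the group
$V$. Those that preserve the dictionary order form $F$, and those that preserve
the cyclic order form $T$. The {\em table size} $\|g\|$ is the least number of
entries in a table of $g$.

Let $|g|_{\Delta}$ be the word length over a finite generating set $\Delta$ of
$V$. We use three facts from \cite[3.5--3.7]{Bi04}:

\smallskip

\noindent $\bullet$ The composite of tables with $m$ and $m'$ entries has at
most $m+m'$ entries.

\noindent $\bullet$ Every word in a maximal prefix code of cardinality $m$ has
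length $<m$.

\noindent $\bullet$ $\|g\|\le C_{\Delta}\,|g|_{\Delta}$ for all $g\ne 1$.

\smallskip

For prefix-incomparable words $v,w$, the {\em transposition} $(v|w)$ exchanges
$vz$ and $wz$ for all $z$, and fixes all other points. We will use
$s=(00|1)$ and the elements
\[
\sigma=\begin{bmatrix}00&01&1\\ 0&10&11\end{bmatrix},
\qquad
p_{\gamma}=\begin{bmatrix}00&010&011&1\\ 00&01&1\bar\gamma&1\gamma\end{bmatrix}
\quad(\gamma\in\{0,1\},\ \bar\gamma=1-\gamma).
\]
We think of the point $1z$ as a stack with content $z$. Then $p_{\gamma}$
pushes the bit $\gamma$. The next lemma is an explicit variant of
\cite[Lemma 3.11]{Bi04}.

\begin{lem}\label{gate}
For $v=v_1\dots v_m\in\{0,1\}^m$, let $p_v=p_{v_1}\cdots p_{v_m}$ and
$s_v=p_v\,s\,p_v^{-1}$.

\noindent {\bf (1)} If $v,w\in\{0,1\}^m$ are distinct, then
$s_vs_ws_v=(1v|1w)$.

\noindent {\bf (2)} Let $\pi$ be a permutation of $\{0,1\}^m$ with $\pi^2=1$.
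Let $[\pi]$ be the product of the words $s_vs_{\pi(v)}s_v$ over all $v$ with
$v<\pi(v)$, in dictionary order. Then $[\pi](1vz)=1\,\pi(v)\,z$ for all $v$
and $z$.
\end{lem}
{\bf Proof.} The element $p_v$ fixes the cone $00$ pointwise and maps $1z$ to
$1vz$. Hence $s_v=(00|1v)$, and (1) follows. The factors of $[\pi]$ are then
the disjoint transpositions $(1v|1\pi(v))$, which gives (2). \ $\Box$

\section{The word problem of $V$}

\begin{thm}\label{main}
The word problem of $V$, over any finite generating set, is complete for \LD\
under uniform projections.
\end{thm}
{\bf Proof.} Membership in \LD\ is proved in \cite{Bi26}. We prove hardness
in three steps.

\smallskip

\noindent (1) We express any language in \LD\ by a recursion of logarithmic
depth with bounded branching.

\noindent (2) We carry out this recursion by a word over $p_0,p_1,s$.

\noindent (3) We show that this word is produced by a uniform projection.

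\medskip

\noindent {\bf (1) A shallow recursion.} The following lemma is a form of the
parallel simulation of pushdown automata due to Dymond and Ruzzo \cite{DR}.
Appendix A1 proves it in the form that we need.

\begin{lem}\label{rec}
Let $L\in\LD$. There are integers $b,d=\Theta(\log n)$, computable from $n$ in
time $O(\log n)$, and for each input $u$ of length $n\ge2$ there are functions
$f_0,\dots,f_d:\{0,1\}^b\to\{0,1\}^b$, with the following properties.

\noindent {\bf (a)} $f_0(x)$ is computable from $n$ and $x$ in time
$O(\log n)$, reading at most one letter of $u$.

\noindent {\bf (b)} For $k\ge1$ we have
$f_k(x)=\varphi_{k,11}(x,y_1,\dots,y_{10})$, where
\[
y_i=f_{k-1}\big(\varphi_{k,i}(x,y_1,\dots,y_{i-1})\big)\qquad(1\le i\le10).
\]
The functions $\varphi_{k,i}$ take values in $\{0,1\}^b$. They are computable
from $n,k,i$ and their arguments in time $O(\log n)$, without reading $u$.

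\noindent {\bf (c)} $u\in L$ iff $f_d(0^b)=0^b$.
\end{lem}

\noindent {\bf (2) The word.} We construct words $W_0,\dots,W_d$ such that
\begin{equation}\label{W}
W_k(1\,x\,y\,z)\ =\ 1\,x\,(y\oplus f_k(x))\,z
\qquad\mbox{for all }x,y\in\{0,1\}^b,\ z\in\{0,1\}^{\omega},
\end{equation}
where $\oplus$ is bitwise addition modulo 2. Nothing is required outside the
cone $1$.

Intermediate results will be erased by computing them a second time, as in
Bennett \cite{Be}. Reversible circuits and commutation tests were used in
Thompson groups by Birget \cite{Bi06}, over an infinite generating set. Here
three generators suffice, because each gate touches only the top $O(\log n)$
bits of the stack. The data of all pending calls lie in the suffix $z$, where
they add nothing to the word length.

Let $W_0=[\pi]$ for the map $\pi(x,y)=(x,\,y\oplus f_0(x))$. For $k\ge1$, we
view a word of length $14b$ as a list of registers of $b$ bits each,
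\[
X,\ Y,\ Y_1,\ \dots,\ Y_{10},\ x,\ y .
\]
Each of the following assignments is a permutation whose square is $1$. We give
the same name to the word obtained from it by Lemma \ref{gate}.
\[
\begin{array}{lll}
A_i: & X:=X\oplus\varphi_{k,i}(x,Y_1,\dots,Y_{i-1}) & (1\le i\le10),\\
C_i: & Y_i:=Y_i\oplus Y & (1\le i\le10),\\
M: & y:=y\oplus\varphi_{k,11}(x,Y_1,\dots,Y_{10}). &
\end{array}
\]
Put $E_i=A_i\,W_{k-1}\,C_i\,W_{k-1}\,A_i$, and
\[
W_k\ =\ p_0^{-12b}\ E_1\cdots E_{10}\ M\ E_{10}\cdots E_1\ p_0^{12b}.
\]

Assume (\ref{W}) for $k-1$. Then $W_{k-1}$ performs
$Y:=Y\oplus f_{k-1}(X)$ and leaves the rest of the stack unchanged. So if
$X=Y=0^b$, the only net effect of $E_i$ is
\[
Y_i:=Y_i\oplus f_{k-1}\big(\varphi_{k,i}(x,Y_1,\dots,Y_{i-1})\big).
\]
Now apply $W_k$ to $1xyz$, starting with the rightmost factor. First, twelve
zero registers are pushed. Then $E_1,\dots,E_{10}$ write the values
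$y_1,\dots,y_{10}$ of Lemma \ref{rec}(b) into $Y_1,\dots,Y_{10}$, and $M$ adds
$f_k(x)$ to $y$. Next, $E_{10},\dots,E_1$ reset $Y_{10},\dots,Y_1$ to zero, in
this order. Finally the twelve zero registers are popped. This proves
(\ref{W}).

Let $t=(1\,0^{2b}\,0\,|\,1\,0^{2b}\,1)$, written as in Lemma \ref{gate}(1), and
define
\[
R(u)\ =\ W_d\ t\ W_d^{-1}\ t .
\]
With $v=f_d(0^b)$, equation (\ref{W}) gives
$W_d\,t\,W_d^{-1}=(1\,0^b\,v\,0\,|\,1\,0^b\,v\,1)$. This equals $t$ iff
$v=0^b$. Hence $R(u)=1$ in $V$ iff $u\in L$.

\medskip

\noindent {\bf (3) Length and uniformity.} Call a word {\em elementary} if it
is $t$, or $p_0^{\pm12b}$, or one of the words $[\pi]$ used above. We allow a
blank letter, which represents $1$. Pad all elementary words with blanks to a
common length $2^{O(b)}$ that is a power of 2. In $[\pi]$ we arrange the
padding so that a position is a concatenation of three binary fields: the word
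$v$, the choice of a factor in $s_vs_{\pi(v)}s_v$, and an offset in that
factor. All positions with $v\ge\pi(v)$ are blank. A letter of $[\pi]$ is then
found in time $O(b)$, with one evaluation of $\pi$.

For $k\ge1$ the word $W_k$ has the form
\[
G_{k,0}\,W_{k-1}\,G_{k,1}\,W_{k-1}\ \cdots\ W_{k-1}\,G_{k,40},
\]
where each $G_{k,j}$ is a product of at most three elementary words. Number
these 81 factors from 0 to 80.

We lay out $W_d$ in $128^d$ slots, each with room for four elementary words. To
fill the slot with address $(j_d,\dots,j_1)\in\{0,\dots,127\}^d$, find the
largest $k$ such that $j_k\notin\{1,3,\dots,79\}$. If there is no such $k$, the
slot contains $W_0$. If $j_k$ is even and at most $80$, and
$j_{k-1}=\dots=j_1=0$, it contains $G_{k,j_k/2}$. Otherwise it is blank. By
induction on $d$, the slots in dictionary order spell $W_d$, up to blanks.

The total length is $2^{O(d+b)}=n^{O(1)}$, and any letter is found in time
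$O(\log n)$. The input is consulted only inside $W_0$, through one evaluation
of $f_0$. A letter of $W_d^{-1}$ is obtained by complementing the address and
inverting the letter found there. We pad the two copies of $t$ to the length of
$W_d$. Thus $R$ is a uniform projection.

It remains to pass to a given generating set $\Delta$. Every element of $V$ is
a product of commutators, so it is represented by a word of even length over
$\Delta^{\pm1}$. By appending cancelling pairs we can represent
$p_0^{\pm1}$, $p_1^{\pm1}$, $s$ and the blank by words of one common length, a
power of 2. Substituting these words gives a uniform projection again. \ $\Box$

\medskip

The last paragraph applies equally to any finitely generated group that
contains $V$. So we obtain:

\begin{cor}
Every finitely generated group that contains $V$ has a \LD-hard word problem.
The word problem of $V$ is in {\rm L} iff every deterministic context-free
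language is in {\rm L}.
\end{cor}

By Theorem \ref{main}, improving the space bound for $V$ amounts to improving
it for \LD. There the bound $O(\log^2n)$ goes back to Lewis, Stearns and
Hartmanis \cite{LSH}. We gain a factor $\log\log n$ by using the following
theorem of Cook and Mertz \cite{CM}, in the form given by Williams
\cite[Theorem 2.2]{Wi}: {\em Tree evaluation for trees of height at most $h$
and fan-in at most $c$, with values of $b$ bits, can be done in space
$O(cb+h\log(cb))$.} As in \cite{Wi}, we apply it to instances that are never
written down.

\begin{pro}
{\bf (1)} Every language in \LD, and in particular the word problem of $V$, is
in {\rm DSpace}$(\log^2n/\log\log n)$.

\noindent {\bf (2)} The word problem of $V$ is in {\rm DTime}$(n\log^3n)$, on
a multitape Turing machine.
\end{pro}
{\bf Proof.} {\bf (1)} Take the functions of Lemma \ref{rec}, and let
$j=\lfloor\log_{21}\sqrt b\rfloor$. We may assume $j\ge1$. By part (b),
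$f_k(x)$ is computed by a circuit with 21 gates of fan-in at most 11, whose
wires carry $b$ bits. Each gate is $f_{k-1}$ or some $\varphi_{k,i}$.
Substituting repeatedly, we get a circuit for $f_k(x)$ with at most
$21^j\le\sqrt b$ gates. Each gate is now $f_{k'}$, where $k'=\max(k-j,0)$, or
one of the functions $\varphi$. The description of this circuit fits in $O(b)$
bits.

Unfold the circuit into a tree, giving each unary gate a dummy second child.
This is an instance of tree evaluation of height $O(\sqrt b)$ and size
$2^{O(b)}$. By the theorem above, its value is found in space $O(b)$. Whenever
that algorithm reads a bit of the instance, we compute the bit. This takes
space $O(b)$ and at most one recursive evaluation of $f_{k'}$. So if $S(k)$ is
the space used to evaluate $f_k$, then $S(k)\le S(k')+O(b)$ and $S(0)=O(b)$.
Therefore $S(d)=O(bd/j)=O(\log^2n/\log\log n)$.

\smallskip

\noindent {\bf (2)} Store a table by writing the prefix trees of its two codes
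in preorder, with equal labels on corresponding leaves. Let $\varphi$ and
$\psi$ be tables with at most $m$ entries. One simultaneous scan of the image
tree of $\varphi$ and the domain tree of $\psi$ traverses their union $U$,
which has $O(m)$ vertices. During the scan we give new labels to the leaves of
$U$. We also record, for each leaf of the two scanned trees, the labelled
subtree of $U$ below it.

To obtain a table of $\psi\circ\varphi$, we attach these subtrees to the
corresponding leaves of the domain tree of $\varphi$ and of the image tree of
$\psi$. This is done by sorting $O(m)$ records of $O(\log m)$ bits, first by
old label and then by destination. With merge sort it takes time
$O(m\log^2m)$.

Now multiply the $n$ given generators along a balanced binary tree. The tables
on each level have $O(n)$ entries in all, so the total time is $O(n\log^3n)$.
The product is $1$ iff its two labelled trees are equal. \ $\Box$

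\section{The word problems of $F$ and $T$}

The gates of Section 3 do not preserve the dictionary order. In $F$ we
represent values by translations instead. The construction uses nested wreath
products, which also underlie the NC$^1$-hardness result of \cite{BFLW}.

\begin{thm}\label{thmF}
Tree evaluation reduces in logarithmic space to the word problem of $F$, and
hence to the word problem of $T$.
\end{thm}
{\bf Proof.} Put $c_i=0^{1-i}1$ for $i\le0$, and $c_i=1^i0$ for $i>0$. The
cones $c_i$ are disjoint, and $\sigma(c_iz)=c_{i+1}z$. Let $\rho\in F$ map
$01z$ to $01\,\sigma(z)$ and fix all other points. Let
\[
\mu=\begin{bmatrix}000&001&01&10&11\\ 00&0100&0101&011&1\end{bmatrix}\in F,
\qquad\mbox{so that }\ \mu(01z)=01\,c_0\,z .
\]
Then $\eta_i=\rho^i\mu\,\rho\,\mu^{-1}\rho^{-i}$ maps $01c_iz$ to
$01c_i\,\sigma(z)$ and fixes all other points.

Say that a word {\em has value} $j$ if it agrees with $\rho^j$ on the cone
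$01$. Values add under multiplication. For a function
$\psi:\{0,\dots,K^2-1\}\to\{0,\dots,K^2-1\}$, let
$P_{\psi}=\prod_i\eta_i^{\psi(i)}$. This element can be written as a word of
length $O(K^4)$. If $U$ has a value $j$ in the domain of $\psi$, then
$\mu^{-1}U^{-1}P_{\psi}\,U\mu$ has value $\psi(j)$. Indeed, its five factors
act as follows:
\[
01z\mapsto01c_0z\mapsto01c_jz\mapsto01c_j\sigma^{\psi(j)}(z)
\mapsto01c_0\sigma^{\psi(j)}(z)\mapsto01\sigma^{\psi(j)}(z).
\]

Consider an instance of tree evaluation of height $h\ge1$. Let ${\rm val}(v)$
be the value received by the vertex $v$. Put $a_v=K$ if $v$ is a left child,
and $a_v=1$ otherwise. We define a word $U_v$ of value $a_v\,{\rm val}(v)$. For
a leaf we take the appropriate power of $\rho$. If $v$ has left child $v'$,
right child $v''$ and operation $\phi_v$, we put
$\psi(Ki+j)=a_v\,\phi_v(i,j)$ for $0\le i,j<K$, and
\[
U_v=\mu^{-1}\,(U_{v'}U_{v''})^{-1}\,P_{\psi}\,U_{v'}U_{v''}\,\mu .
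\]
Since $U_{v'}U_{v''}$ has value $K\,{\rm val}(v')+{\rm val}(v'')$, the word
$U_v$ has the required value.

Let $U$ be the word of the root, and let $j$ be its value. Then
$U\eta_0U^{-1}=\eta_j$, so $U\eta_0U^{-1}\eta_0^{-1}=1$ iff $j=0$. This word
has length $O(4^hK^4)$. It can be printed by a recursion that stores $O(1)$
bits per level, together with counters of logarithmic length. As the instance
has size at least $\max(2^h,K^2)$, the space used is logarithmic. \ $\Box$

\section{Distortion}

Let $H\le V$ be finitely generated. Its {\em distortion} is the function
\[
\delta(n)=\max\{|h|_H\ :\ h\in H,\ |h|_{\Delta}\le n\},
\]
where $|h|_H$ is the word length over a finite generating set of $H$. Two
functions are {\em linearly equivalent} if $f_1(n)=O(f_2(O(n)))$ and
$f_2(n)=O(f_1(O(n)))$. Birget \cite{Bi04} showed that every Dehn function of a
finitely presented group is linearly equivalent to a distortion of $V$. His
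Question (2) asks for the converse.

\begin{thm}\label{dist}
Let $\lambda\ge r\ge2$ be integers, and let $\alpha=\log_r\lambda$. Then $V$
has a finitely generated subgroup whose distortion is linearly equivalent to
$n^{\alpha}$ if $\lambda>r$, and to $n\log n$ if $\lambda=r$.
\end{thm}

Taking $r$ and $\lambda$ to be powers of 2 gives every rational $\alpha>1$. On
the other hand, a Dehn function that is $o(n^2)$ is $O(n)$ (Gromov; see
\cite{Bo} for a proof). Hence:

\begin{cor}
The functions $n\log n$ and $n^{\alpha}$, for rational $\alpha$ with
$1<\alpha<2$, are distortions of $V$ up to linear equivalence. None of them is
linearly equivalent to the Dehn function of a finitely presented group.
\end{cor}

Our subgroups lie in ${\mathbb Z}\wr G$, where $G$ is a free group. They come
from ideals of the group ring, as do the polynomially distorted subgroups of
${\mathbb Z}\wr{\mathbb Z}$ of Davis and Olshanskii \cite{DO}, whose exponents
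are integers. Riley \cite{Ri} found exponentially distorted subgroups of
${\mathbb Z}\wr G$.

We write the elements of ${\mathbb Z}\wr G$ as pairs $(f,g)$ with
$f\in{\mathbb Z}G$ and $g\in G$. Let $\|f\|_1=\sum_x|f(x)|$. Let $X(f)$ be the
smallest subtree of the Cayley tree of $G$ that contains $1$ and the support of
$f$, and let $|X(f)|$ be its number of vertices. A walk around this subtree
shows that $(f,g)$ has word length at most $\|f\|_1+2|X(f)|+|g|$.

That ${\mathbb Z}\wr G$ embeds in $V$ is known \cite{BS,BB}. We need an
embedding with a length estimate.

\begin{lem}\label{wr}
Let $G$ be a free group of finite rank at least 2. There is an embedding
${\mathbb Z}\wr G\le V$ and a constant $C$ such that
$\|f\|_1+|X(f)|+|g|\le C\,|h|_{\Delta}$ for all $h=(f,g)\ne1$.
\end{lem}
{\bf Proof.} Form a rooted tree whose vertices are the reduced words $x$ of $G$
and the words $x\#w$ with $w\in\{0,1\}^*$, ordered by the prefix relation.
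Label the edges below $x$ bijectively by a finite maximal prefix code, in a way
that depends only on the last letter of $x$. (The root has a code of its own.)
Label the two edges below $x\#w$ by $0$ and $1$. Reading the labels identifies
the ends of this tree with $\{0,1\}^{\omega}$. Let $\kappa(x)$ be the label of
the path to $x\#$.

The group $G$ acts on the ends by left multiplication followed by free
reduction. A generator does not change the last letter of a reduced word of
length 2. So it acts by a prefix replacement on the ends below each such word.
It also does so on the ends below $x\#$ for $|x|\le1$. Thus $G$ acts by
elements of $V$, with $g(\kappa(x)z)=\kappa(gx)z$. Let the generator of
${\mathbb Z}$ act as $\sigma$ inside the cone $\kappa(1)$, and trivially
elsewhere. We get a faithful action of ${\mathbb Z}\wr G$, in which
\[
h(\kappa(x)z)=\kappa(gx)\,\sigma^{f(gx)}(z).
\]

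Take a table of $h$ with $N=\|h\|$ entries and image code $Q$. If $f(y)\ne0$,
then $h^{-1}$ is not a single prefix replacement on the cone $\kappa(y)$. So
$\kappa(y)$ is an inner vertex of the prefix tree of $Q$, and the entries below
it give a table of $\sigma^{f(y)}$. Now $\sigma^j$ shortens some prefix by
$|j|$ letters, so its tables have more than $|j|$ entries. Hence
$\|f\|_1\le N$. Moreover, if $f\ne0$, the vertices of $X(f)$ give distinct
inner vertices of the prefix tree of $Q$. So $|X(f)|\le N$.

If $\kappa(g)$ is a prefix of a word of $Q$, then $|\kappa(g)|<N$. Otherwise
$\kappa(g)=wv$ with $w\in Q$. Then $h^{-1}$ maps the cone $\kappa(g)$ onto some
cone $w'v$, which must be the cone $\kappa(1)$. In both cases
$|g|\le|\kappa(g)|\le N+|\kappa(1)|$. The lemma follows, since
$N\le C_{\Delta}|h|_{\Delta}$. \ $\Box$

\bigskip

\noindent {\bf Proof of Theorem \ref{dist}.} Let $G$ be free on $A\cup B$,
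where $A$ and $B$ are disjoint sets of size $r$. In ${\mathbb Z}G$ put
\[
S_A=\sum_{a\in A}a,\qquad S_B=\sum_{b\in B}b,\qquad
d_A=\lambda-S_A,\qquad d_B=\lambda-S_B .
\]
Let $H\le{\mathbb Z}\wr G$ be generated by $A\cup B$, $(d_A,1)$ and $(d_B,1)$.
Its elements are the pairs $(f,g)$ with $f=u\,d_A+v\,d_B$ for some
$u,v\in{\mathbb Z}G$. Let $D(n)=n^{\alpha}/(\lambda-r)$ if $\lambda>r$. Let
$D(n)=n\log_2n$, with $D(0)=0$, if $\lambda=r$.

\medskip

\noindent {\bf Claim.} {\em If $f=u\,d_A+v\,d_B$, then $u$ and $v$ are
supported in $X(f)$, and $\|u\|_1+\|v\|_1\le D(\|f\|_1)$.}

\smallskip

\noindent Proof of the Claim: The edges from $x$ to $xa$ ($a\in A$) form a
{\em star} $(x,A)$ in the Cayley tree. Define $(x,B)$ in the same way. The
stars partition the edges. So if we join each star to its $r+1$ vertices, we
obtain a bipartite tree. We root it at the vertex $1$; then each star has $r$
children. Give the stars the weights $w(x,A)=u(x)$ and $w(x,B)=v(x)$. For each
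$x\in G$, the value $f(x)$ is a linear combination of the weights of the stars
adjacent to $x$, and each coefficient is $\lambda$ or $-1$.

For a node $\nu$ of the bipartite tree, let $n(\nu)$ be the sum of $|f(x)|$
over all $x\in G$ at or below $\nu$. We show that a star $\nu$ with children
$x_1,\dots,x_r$ satisfies
\begin{equation}\label{star}
|w(\nu)|\ \le\ \min_i n(x_i)^{\alpha}\ \le\ n(\nu)^{\alpha}/\lambda .
\end{equation}
The second inequality holds because $r^{\alpha}=\lambda$. The first is trivial
for all sufficiently deep stars, since $w$ has finite support. Suppose that it
holds for the stars below $\nu$. Then the equation for $f(x_i)$ gives
\[
|w(\nu)|\ \le\ |f(x_i)|+\sum_{\nu'}\lambda\,|w(\nu')|
\ \le\ |f(x_i)|^{\alpha}+\sum_{\nu'}n(\nu')^{\alpha}\ \le\ n(x_i)^{\alpha},
\]
where $\nu'$ ranges over the children of $x_i$. Here we used that $f(x_i)$ is
an integer and that $\alpha\ge1$. This proves (\ref{star}).

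If $w(\nu)\ne0$, then by (\ref{star}) each of the $r\ge2$ branches below $\nu$
meets the support of $f$. The center of $\nu$ therefore lies on a path between
two points of this support, and so it belongs to $X(f)$.

For the norm estimate, note that $D$ is non-decreasing and superadditive on
${\mathbb N}$, and that
\begin{equation}\label{super}
D(n_1+\dots+n_r)\ \ge\ D(n_1)+\dots+D(n_r)+\min_i n_i^{\alpha}.
\end{equation}
Indeed, if $\lambda>r$, then $(\sum n_i)^{\alpha}-\sum n_i^{\alpha}$ is
non-decreasing in each variable. So it is at least
$(r^{\alpha}-r)\min_in_i^{\alpha}$. If $\lambda=r$, then (\ref{super}) holds
because the smallest $n_i$ is at most half of the sum. By (\ref{star}),
(\ref{super}) and induction from below, the sum of $|w|$ over the stars at or
below any node $\nu$ is at most $D(n(\nu))$. At the root this proves the Claim.

\medskip

Applied to $f=0$, the Claim shows that $u$ and $v$ are always determined by
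$f$. Counting the generators $(d_A,1)^{\pm1}$ and $(d_B,1)^{\pm1}$ in a word,
and walking around $X(f)$, we get
\[
\|u\|_1+\|v\|_1\ \le\ |(f,g)|_H\ \le\ D(\|f\|_1)+2|X(f)|+|g| .
\]
By Lemma \ref{wr}, the distortion of $H$ in $V$ is $O(D(n))$.

For the lower bound, take
\[
u=\sum_{k=0}^{m-1}\lambda^{m-1-k}S_A^{\,k},\qquad
v=-\sum_{k=0}^{m-1}\lambda^{m-1-k}S_B^{\,k}.
\]
The sums telescope, giving $f=u\,d_A+v\,d_B=S_B^{\,m}-S_A^{\,m}$. Both
$\|f\|_1$ and $|X(f)|$ are $O(r^m)$, so $|(f,1)|_{\Delta}=O(r^m)$. On the other
hand, $\|u\|_1=\sum_{k<m}\lambda^{m-1-k}r^k$. This is at least
$(r^m)^{\alpha}/\lambda$, and it equals $m\,r^{m-1}$ when $\lambda=r$. Since
the distortion is non-decreasing, it is $\Omega(D(n))$. \ $\Box$

\bigskip

\noindent {\bf Questions.} {\bf (1)} Is the word problem of $F$ complete for
\LD? Our proof for $V$ passes arbitrary arguments to recursive calls, and we do
not know how to do this with order-preserving maps.

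\smallskip

\noindent {\bf (2)} For which real numbers $\alpha\in(1,2)$ is $n^{\alpha}$ a
distortion of $V$?

\section{Appendix A1}

In this appendix we prove Lemma \ref{rec}. The method of doubling the number of
simulated steps comes from \cite{DR}.

\medskip

\noindent {\bf The machine.} Take a machine for $L$ as in Sudborough's theorem.
We combine its control state, its work tape and its head positions into one
{\em state} of $O(\log n)$ bits. We may assume that the stack alphabet is
$\{0,1\}$, that the stack is initially empty, and that each state $q$ has one
of two kinds of {\em instruction}:

\smallskip

\noindent $\bullet$ push a bit $\gamma$ and go to a state $q'$;

\noindent $\bullet$ pop a bit $\gamma$ and go to a state $q_{\gamma}$.

\smallskip

\noindent (A move that ignores the stack becomes a push followed by a pop. A
bottom marker is pushed at the start.) The instruction of $q$ is computable in
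time $O(\log n)$ from $q$ and the input letter scanned in $q$.

Instead of halting, the machine stays in an accepting state $q_{\rm acc}$, or
in a rejecting state, and pushes forever. So for a suitable
$N=\Theta(\log n)$ we have $u\in L$ iff the machine is in $q_{\rm acc}$ after
$2^N$ steps from its initial state $q_{\rm in}$.

We will also start runs from other states and stacks. A run is {\em blocked}
when it has to pop from an empty stack. The top of the stack is written on the
left.

\medskip

\noindent {\bf Summaries and queries.} The {\em summary} of a finite run is the
tuple $(e,q_*,H,\ell,\tau,p')$. Here $e$ is the number of steps, $q_*$ is the
final state, and $H$ is the final height of the stack. Moreover, $\ell$ is the
least height, $\tau$ is the first time at which this height occurs, and $p'$ is
the state at time $\tau$. If a run is cut into a bounded number of consecutive
pieces, its summary is obtained from their summaries by $O(1)$ additions and
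comparisons.

Let $S(q,t)$ be the stack after $t$ steps from state $q$ and the empty stack,
provided that these steps can be made. A {\em $k$-block} is a triple
$B=(q,t,h)$ such that $t\le2^k$, the stack $S(q,t)$ is defined, and
$h\le|S(q,t)|$. It denotes the word $\langle B\rangle$ formed by the bottom $h$
bits of $S(q,t)$.

A {\em $k$-query} is a triple $(B,p,m)$, where $B=(q,t,h)$ is a $k$-block, $p$
is a state, and $m\le2^k$. Its {\em answer} is the summary of the run that
starts in $p$ with stack $\langle B\rangle$, and stops after $m$ steps or when
it is blocked. From time $\tau$ on, this run does not touch the bottom $\ell$
bits. So its final stack is
\begin{equation}\label{two}
\langle(p',\,e-\tau,\,H-\ell)\rangle\ \langle(q,t,\ell)\rangle ,
\end{equation}
which is a concatenation of two $k$-blocks.

\medskip

\noindent {\bf Claim 1.} {\em Suppose a stack is given as
$\langle B_1\rangle\cdots\langle B_j\rangle$, where the $B_i$ are $k$-blocks.
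Consider the run from a state $p$ on this stack, for $m\le2^k$ steps or until
it is blocked. With at most $j$ adaptive $k$-queries we can find its summary,
and a list of at most $j+1$ $k$-blocks for its final stack.}

\smallskip

\noindent Proof: Ask $(B_1,p,m)$. If $e=m$ or $j=1$, the run is over, and we
replace $B_1$ by the two blocks in (\ref{two}). Otherwise the run on
$\langle B_1\rangle$ was blocked. Then the true stack after $e$ steps is
$\langle B_2\rangle\cdots\langle B_j\rangle$, and we continue in the same way
with $(B_2,q_*,m-e)$. To get the summary, add to the heights in each answer the
lengths of the blocks underneath, and combine the pieces.

\medskip

\noindent {\bf Claim 2.} {\em A $(k+1)$-query can be answered with at most ten
adaptive $k$-queries and $O(1)$ additions, subtractions and comparisons.}

\smallskip

\noindent Proof: Let the query be $((q,t,h),p,m)$. Write $t=t_1+t_2$ and
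$m=m_1+m_2$, with all four terms at most $2^k$. Start in state $q$ with the
empty block $(q,0,0)$. Apply Claim 1 for $t_1$ steps, and then for $t_2$ more
steps. This uses at most $1+2$ queries, and expresses $S(q,t)$ by at most three
$k$-blocks. Keep the bottom $h$ bits, by lowering the last coordinates of these
blocks. Now start in state $p$, and apply Claim 1 for $m_1$ steps and then for
$m_2$ more steps. This uses at most $3+4$ queries. The summaries of these last
two runs give the answer.

\medskip

\noindent {\bf The functions $f_k$.} Choose $b=\Theta(\log n)$ so that states,
instructions, $k$-queries for $k\le N$, and their answers all fit in $b$ bits.
Let $f_0$ map a state to its instruction. For $0\le k\le N$, let $f_{k+1}$ map
a $k$-query to its answer. A $0$-query $((q,t,h),p,m)$ is answered from the
instructions of $q$ and $p$, that is, by two calls to $f_0$. The functions
$f_2,\dots,f_{N+1}$ are computed by Claim 2.

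Finally, let $d=N+2$. The function $f_d$ ignores its argument and asks the
$N$-query $((q_{\rm in},0,0),q_{\rm in},2^N)$. It returns $0^b$ if the final
state is $q_{\rm acc}$, and $1^b$ otherwise.

Add dummy calls so that each procedure makes exactly ten. For $i\le10$, let
$\varphi_{k,i}$ compute the $i$th call from the argument and the earlier
answers. Let $\varphi_{k,11}$ compute the result. Each of these functions
performs a bounded number of operations on numbers of $O(\log n)$ bits, so it
takes time $O(\log n)$.

On ill-formed arguments we run the same procedures, with outputs truncated to
$b$ bits, and we take the recursion (b) as the definition of $f_k$. We let
$f_0$ be $0^b$ on words that do not encode states. This does not affect the
valid queries, because a valid query leads only to valid queries. Properties
(a), (b) and (c) now hold. \ $\Box$

\begin{thebibliography}{99}

\bibitem{BFLW} L.~Bartholdi, M.~Figelius, M.~Lohrey, A.~Wei\ss, Groups with
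ALOGTIME-hard word problems and PSPACE-complete compressed word problems,
{\em ACM Trans.\ Comput.\ Theory} 14 (2022); arXiv:1909.13781.

\bibitem{Be} C.H.~Bennett, Logical reversibility of computation,
{\em IBM J.\ Res.\ Develop.} 17 (1973) 525--532.

\bibitem{BB} D.~Bennett, C.~Bleak, A dynamical definition of f.g.\ virtually
free groups, {\em Internat.\ J.\ Algebra Comput.} 26 (2016).

\bibitem{Bi04} J.-C.~Birget, The groups of Richard Thompson and complexity,
{\em Internat.\ J.\ Algebra Comput.} 14 (2004) 569--626; arXiv:math/0204292.

\bibitem{Bi06} J.-C.~Birget, Circuits, coNP-completeness, and the groups of
Richard Thompson, {\em Internat.\ J.\ Algebra Comput.} 16 (2006);
arXiv:math/0310335.

\bibitem{Bi26} J.-C.~Birget, On the complexity of the word problem of the
R.~Thompson group $V$, arXiv:2203.08592, version of May 2026.

\bibitem{BS} C.~Bleak, O.~Salazar-D\'{\i}az, Free products in R.~Thompson's
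group $V$, {\em Trans.\ Amer.\ Math.\ Soc.} 365 (2013).

\bibitem{Bo} B.H.~Bowditch, A short proof that a subquadratic isoperimetric
inequality implies a linear one, {\em Michigan Math.\ J.} 42 (1995) 103--107.

\bibitem{CFP} J.W.~Cannon, W.J.~Floyd, W.R.~Parry, Introductory notes on
Richard Thompson's groups, {\em Enseign.\ Math.} 42 (1996) 215--256.

\bibitem{CM} J.~Cook, I.~Mertz, Tree evaluation is in space
$O(\log n\cdot\log\log n)$, {\em Proc.\ 56th STOC} (2024).

\bibitem{CMWBS} S.~Cook, P.~McKenzie, D.~Wehr, M.~Braverman, R.~Santhanam,
Pebbles and branching programs for tree evaluation,
{\em ACM Trans.\ Comput.\ Theory} 3 (2012).

\bibitem{DO} T.~Davis, A.Yu.~Olshanskii, Subgroup distortion in wreath products
of cyclic groups, {\em J.\ Pure Appl.\ Algebra} 215 (2011); arXiv:1009.4364.

\bibitem{DR} P.W.~Dymond, W.L.~Ruzzo, Parallel RAMs with owned global memory
and deterministic context-free language recognition, {\em J.\ ACM} 47 (2000)
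16--45.

\bibitem{LS} J.~Lehnert, P.~Schweitzer, The co-word problem for the
Higman-Thompson group is context-free, {\em Bull.\ London Math.\ Soc.} 39
(2007) 235--241.

\bibitem{LSH} P.M.~Lewis, R.E.~Stearns, J.~Hartmanis, Memory bounds for
recognition of context-free and context-sensitive languages, {\em Proc.\ 6th
Symp.\ on Switching Circuit Theory and Logical Design} (1965) 191--202.

\bibitem{Ri} T.~Riley, Exponentially distorted subgroups in wreath products,
arXiv:2211.02687.

\bibitem{Su} I.H.~Sudborough, On the tape complexity of deterministic
context-free languages, {\em J.\ ACM} 25 (1978) 405--414.

\bibitem{Wi} R.~Williams, Simulating time with square-root space,
{\em Proc.\ 57th STOC} (2025); arXiv:2502.17779.

\end{thebibliography}

\end{document}
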